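\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\kk}{\mathbf k}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Un}{Un}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Def}{Def}

\begin{document}

\title[The unipotent fundamental group and the Torelli theorem]
{The unipotent fundamental group and the Torelli theorem
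for a curve in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction and convention}
\subsection{Introduction}
Our starting point is a theorem of I.~Shafarevich \cite{Sh}.

\begin{theorem}\label{shafarevich}
Let $X$ be a smooth projective connected curve of genus $g$ over an
algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item
The pro-$p$ completion of $\pi_1(X,x)$ is a free pro-$p$ group of
some rank $\gamma\leq g$.
\item
We have $\gamma=g$ if and only if $X$ is ordinary, that is, if and
only if the Frobenius map on $H^1(X,\cO_X)$ is bijective.
\end{enumerate}
\end{theorem}

So the $\Fp$-fundamental group of a projective curve remembers one
integer. T.~Terasoma \cite{T} obtained the Hopf algebra of functions on
this group from the bar complex of the Artin-Schreier DGA. Its
coproduct uses only the associative structure of the DGA. Its product,
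the homotopy shuffle product, uses the homotopies for the commutativity
of a Cech complex.

The Artin-Schreier DGA is the homotopy fixed part of the Frobenius map
on the Cech DGA $R\Gamma(X,\cO_X)$. We ask how much of $X$ is present
before one takes this fixed part. The group attached to
$R\Gamma(X,\cO_X)$ is Nori's unipotent fundamental group scheme
$\pi^{uni}(X,x)$ (\cite{N}, \cite{MR}). It is the Tannaka group of the
category $\Un(X)$ of iterated extensions of $\cO_X$, and its largest
pro-etale quotient is the group of Theorem \ref{shafarevich}.

As an associative DGA, $R\Gamma(X,\cO_X)$ depends only on $g$ up to
quasi-isomorphism, because all products and higher products of classes
of degree one lie in $H^2(X,\cO_X)=0$. We prove that its homotopy
commutative structure determines the curve as soon as the curve is not
ordinary.

To include ordinary curves, let $\Un_p(X)$ be the category of vector
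bundles which become, over the algebraic closure of the base field,
iterated extensions of line bundles $L$ with $L^{\otimes p}\simeq\cO$.
Over an algebraically closed field, its Tannaka group is an extension
of $\mu_p^{\gamma}$ by a pro-unipotent group.

\begin{theorem}\label{intro main}
Let $X_1$ and $X_2$ be smooth projective geometrically connected curves
of genus at least two over a perfect field $\kk$ of characteristic
$p>0$. Then $X_1\simeq X_2$ over $\kk$ in each of the following cases.
\begin{enumerate}
\item
$X_1$ is not ordinary, and $\Un(X_1)$ and $\Un(X_2)$ are equivalent as
$\kk$-linear tensor categories. The latter holds for example if
$\pi^{uni}(X_1,x_1)\simeq\pi^{uni}(X_2,x_2)$ for rational points $x_i$.
\item
$\Un_p(X_1)$ and $\Un_p(X_2)$ are equivalent as $\kk$-linear tensor
categories.
\end{enumerate}
\end{theorem}

This gives a complete classification of the homotopy commutative
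algebras of such curves.

\begin{theorem}\label{intro dga}
Let $X_1,X_2$ be as above, with $\kk$ algebraically closed. The
$E_\infty$-algebras $R\Gamma(X_1,\cO)$ and $R\Gamma(X_2,\cO)$ are
equivalent over $\kk$ if and only if either
\begin{enumerate}
\item $X_1\simeq X_2$, or
\item $X_1$ and $X_2$ are both ordinary and have the same genus.
\end{enumerate}
\end{theorem}

The abelianization of $\pi^{uni}$, which is dual to the formal Picard
group, is not enough for these results. The curves with $\gamma=g-1$
depend on $3g-4$ parameters \cite{FG}, and over an algebraically closed
field they all have the same formal Picard group. By Theorem
\ref{intro main}, non-isomorphic curves of this family have
non-isomorphic groups $\pi^{uni}$.

We compare these theorems with earlier work. A curve can be recovered
from a nilpotent quotient of its fundamental group with the mixed Hodge
structure (Hain and Pulte, see \cite{Pu}), or from its pro-$p$
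fundamental group with the Galois action of a $p$-adic field (Mochizuki
\cite{Mo}). In Theorem \ref{intro main} the base field may be
algebraically closed, and the group scheme carries no additional
structure. For the full etale fundamental group, Tamagawa \cite{Ta}
proved, after Raynaud and Pop-Sa\"idi, that only finitely many
projective curves of genus at least two over $\overline{\mathbf F}_p$
have a given group. His conjecture that such a curve is unique as a
scheme is a different problem, which we do not settle here.

Nori \cite[Chapter IV]{N} related the groups $\pi^{uni}$ of curves to
non-commutative formal groups. Mondal and Reinecke \cite{MR}, using the
affine stacks of To\"en, constructed the flat family formed by these
groups, and suggested that unipotent homotopy types might have
anabelian applications. Theorems \ref{intro main} and \ref{intro dga}
show that this family, and the unipotent homotopy type, separate
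non-ordinary curves.

The idea of the proof is easiest to see when $p=2$ and $X$ is not
ordinary. Then $B=F_*\cO_X/\cO_X$ is a theta characteristic, and
$$
\{L\in J\mid H^1(X,B\otimes L)\neq 0\}
$$
is a classical theta divisor through the origin of the Jacobian $J$.
The tensor category $\Un(X)$ knows the formal group of $J$, and it
knows the functor $H^1(X,B\otimes -)$. Hence it knows the formal germ
of this divisor. We show that such a germ determines $J$ and the
divisor, and then apply the classical Torelli theorem.

For odd $p$ the same formula defines Raynaud's theta divisor \cite{R}.
Little is known about its components for an arbitrary curve (see
\cite{To}), and the germ sees only those through the origin. We avoid
this difficulty by replacing $B$ with $B\otimes P$, where $P$ is a
suitable deformation of a trivial bundle of large rank.

Section \ref{categories} describes what a tensor equivalence preserves.
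Section \ref{generic} treats the theta divisor of $B\otimes P$. In
Section \ref{algebraization} we pass from formal groups to abelian
varieties, and Section \ref{reconstruction} completes the proofs.

\subsection{Convention}
Throughout, $\kk$ is a perfect field of characteristic $p>0$. A curve
is smooth, projective, geometrically connected and of genus $g\geq2$.
Its Jacobian is written $J$, and $\theta$ is the class of the principal
polarization. We identify points of $J$ with line bundles and write the
group law additively. The formal group of an abelian variety $A$ is
written $\widehat A$.

A tensor equivalence is a $\kk$-linear symmetric monoidal equivalence.
The category of Artin local $\kk$-algebras with residue field $\kk$ is
written $(Art)$.

We often use the going-down theorem in the following form. If
$f:S\to T$ is flat and $Z\subset T$ is closed and irreducible, then
every generic point of $f^{-1}(Z)$ maps to the generic point of $Z$.

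\section{Tensor categories of bundles and the Frobenius map}
\label{categories}

\subsection{Admissible categories}
The semistable bundles of degree zero on a curve $X$ form an abelian
subcategory of the category of coherent sheaves, and all its objects
have finite length.

\begin{definition}
A strictly full subcategory $\cT$ of the category of semistable bundles
of degree zero on $X$ is called admissible if it contains $\cO_X$ and
is closed under kernels, cokernels, extensions and tensor products.
\end{definition}

Such a category is abelian, and $\Ext^1_{\cT}(\cO_X,E)=H^1(X,E)$ for
$E\in\cT$. In particular it determines $g$. Any equivalence between two
admissible categories is exact.

\begin{example}
By the Jordan-H\"older theorem, $\Un(X)$ and $\Un_p(X)$ are admissible.
\end{example}

\subsection{Locally exact differentials}
Let $F:X\to X$ be the absolute Frobenius map, and set
$B=F_*\cO_X/\cO_X$. Since $\kk$ is perfect, this is the bundle of
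locally exact differentials for the relative Frobenius map with target
$X$. Its formation commutes with extensions of perfect fields. We use
the following known results. The stability is due to Joshi \cite{J},
and the rest is in Raynaud's paper \cite[\S\S 1.8, 4.1]{R}; see also
\cite[\S1]{To}.

\begin{theorem}\label{known}
Assume that $\kk$ is algebraically closed.
\begin{enumerate}
\item
$B$ is a stable bundle of rank $p-1$ and slope $g-1$.
\item
$F^*B$ has a filtration whose successive quotients, from the top, are
$\Omega_X,\Omega_X^{\otimes2},\dots,\Omega_X^{\otimes(p-1)}$.
\item
Let $E$ be a bundle of rank $N\geq1$ and degree zero. The closed set
$$
\Theta(E)=\{L\in J\mid H^1(X,B\otimes E\otimes L)\neq0\}
$$
is either $J$ or the support of an effective divisor algebraically
equivalent to $(p-1)N\theta$. In particular it is not empty.
\end{enumerate}
\end{theorem}

Since $\chi(B\otimes E\otimes L)=0$, we may replace $H^1$ by $H^0$ in
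the definition of $\Theta(E)$. In any family, this locus is locally the
zero set of one function, namely a determinant.

\begin{lemma}\label{basic}
\begin{enumerate}
\item
Assume that $\kk$ is algebraically closed. If $L\in J(\kk)$ and
$B\otimes L\simeq B$, then $L$ is trivial.
\item
$H^1(X,B)\neq0$ if and only if $X$ is not ordinary.
\item
For every curve $X$ there is $E\in\Un_p(X)$ with
$H^1(X,B\otimes E)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The filtration of Theorem \ref{known} (2) is the Harder-Narasimhan
filtration of $F^*B$. Comparing the top quotients of $F^*B$ and
$F^*B\otimes L^{\otimes p}$, we get $L^{\otimes p}\simeq\cO_X$.
Comparing the determinants of $B$ and $B\otimes L$, we get
$L^{\otimes(p-1)}\simeq\cO_X$.

(2) For every bundle $E$, the projection formula gives an exact sequence
\begin{equation}\label{B sequence}
0\to E\to F_*F^*E\to B\otimes E\to0.
\end{equation}
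Taking $E=\cO_X$, we see that $H^1(X,B)$ is the cokernel of the
Frobenius map on $H^1(X,\cO_X)$.

(3) By (2) we may assume that $X$ is ordinary. Over a finite extension
$\kk'$ of $\kk$ there is a line bundle $L$ of exact order $p$. Then
$H^0(L)=0$ and $H^0(F^*L)\neq0$, so $H^0(B\otimes L)\neq0$ by
(\ref{B sequence}). Let $E$ be the direct image of $L$ on $X$. Over
$\overline{\kk}$ it is the sum of the conjugates of $L$, so it has the
required properties.
\end{proof}

In the rest of this section, $\cT_i$ is an admissible category on a
curve $X_i$ for $i=1,2$, and $\alpha:\cT_1\to\cT_2$ is a tensor
equivalence. Objects attached to $X_i$ carry the index $i$.

\begin{proposition}\label{transport}
There is an isomorphism of abelian groups
$$
H^1(X_1,B_1\otimes E)\simeq H^1(X_2,B_2\otimes\alpha E)
$$
which is functorial in $E\in\cT_1$.
\end{proposition}

\begin{proof}
For a vector bundle $E$, consider the natural map
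\begin{equation}\label{frobenius twist}
(E^{\otimes p})^{\mathfrak S_p}\to
(E^{\otimes p})_{\mathfrak S_p}=\operatorname{Sym}^pE.
\end{equation}
Choose a local basis $e_1,\dots,e_r$ of $E$. The invariants have a
basis consisting of the orbit sums of words of length $p$ in the $e_j$.
The orbit of a non-constant word has cardinality divisible by $p$.
Hence the image of (\ref{frobenius twist}) has the basis
$e_1^p,\dots,e_r^p$. It is functorially isomorphic to $F^*E$, by
$f\otimes e\mapsto fe^p$.

The invariants, the coinvariants and the image are formed by kernels
and cokernels. Therefore $F^*$ preserves $\cT_i$, and there is an
isomorphism $\alpha F^*\simeq F^*\alpha$ compatible with $F^*\cO=\cO$.
By (\ref{B sequence}), the group $H^1(X_i,B_i\otimes E)$ is the cokernel
of the map
$$
\Ext^1_{\cT_i}(\cO,E)\to\Ext^1_{\cT_i}(\cO,F^*E)
$$
which applies $F^*$ to an extension. This description is preserved by
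$\alpha$.
\end{proof}

\subsection{Deformations}
For $A\in(Art)$, let $\cT_i(A)$ be the category of vector bundles on
$X_{i,A}$ whose closed fiber belongs to $\cT_i$.

\begin{proposition}\label{families}
The functor $\alpha$ induces equivalences
$\alpha_A:\cT_1(A)\to\cT_2(A)$, compatible with tensor products and with
base change in $(Art)$. For $E\in\cT_1(A)$ there is an $A$-linear
isomorphism
$$
H^1(X_{1,A},B_1\otimes E)\simeq H^1(X_{2,A},B_2\otimes\alpha_AE)
$$
compatible with base change.
\end{proposition}

\begin{proof}
Consider an object $E$ of $\cT_i$ together with a $\kk$-algebra
homomorphism $A\to\End(E)$. For a finite $A$-module $V$, a presentation
of $V$ expresses $V\otimes_AE$ as a cokernel in $\cT_i$. We claim that
$\cT_i(A)$ is the category of those pairs for which
$V\mapsto V\otimes_AE$ is exact. Indeed, an object of $\cT_i(A)$ is an
iterated extension of copies of its closed fiber, so it gives such a
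pair. Conversely, such a pair is a coherent sheaf on $X_{i,A}$, flat
over $A$, whose closed fiber is a vector bundle in $\cT_i$. Hence it is
locally free.

This description is preserved by $\alpha$. Base change and the tensor
product over $A$ are given by cokernels, so they are preserved too. The
last assertion follows from the functoriality in Proposition
\ref{transport}, applied to the action of $A$ on $E$ and to the maps
$E\to A'\otimes_AE$.
\end{proof}

In particular, $\alpha$ identifies the deformation functors $\Def_E$
and $\Def_{\alpha E}$ on $(Art)$. For $E=\cO$ the identification
respects tensor products, so it is an isomorphism of formal groups
\begin{equation}\label{formal iso}
a:\widehat J_1\simeq\widehat J_2.
\end{equation}

\section{Theta divisor of a generic bundle of large rank}
\label{generic}

In this section $\kk$ is algebraically closed. Let $\cM=\cM_N$ be the
moduli stack of semistable bundles of rank $N$ and degree zero on $X$.
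It is smooth and irreducible of dimension $d=N^2(g-1)$. We can write
$\cM=[U/GL_h]$, where $U$ is a smooth irreducible open subset of a Quot
scheme. Irreducibility and codimension may be read on $U$.

\subsection{Jumping loci}
For $L\in J(\kk)$ we set $V_L=(B\otimes L)^{\vee}$ and
$$
Z_L=\{E\in\cM\mid L\in\Theta(E)\}=\{E\in\cM\mid\Hom(V_L,E)\neq0\}.
$$
The bundles $V_L$ are stable of slope $1-g$. They are pairwise
non-isomorphic by Lemma \ref{basic} (1).

\begin{lemma}\label{extension count}
Let $S$ be a vector bundle of rank $r<N$, and set
$e(S)=\deg S+r(g-1)$. The stack of pairs consisting of $E\in\cM$ and an
injection of sheaves $S\to E$ is empty, or irreducible of dimension
$d-Ne(S)$.
\end{lemma}

\begin{proof}
This stack is open in the stack of extensions $0\to S\to E\to Q\to0$,
where $Q$ is any coherent sheaf of rank $N-r$ and degree $-\deg S$. The
stack of such $Q$ is smooth and irreducible of dimension
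$(N-r)^2(g-1)$; see \cite{Ho}. The extensions form a vector bundle stack
over it, of rank
$$
-\chi(Q,S)=r(N-r)(g-1)-N\deg S.
$$
The sum of these two numbers is $d-Ne(S)$.
\end{proof}

The next proposition is a counterpart for curves of the irreducibility
of the free locus of an irreducible matrix pencil in large size
\cite{HKV}.

\begin{proposition}\label{irreducible}
There is an integer $N_0$ such that the following hold for all
$N\geq N_0$ and all $L\neq L'$ in $J(\kk)$.
\begin{enumerate}
\item $Z_L$ is irreducible of codimension one in $\cM$.
\item $Z_L\cap Z_{L'}$ is irreducible of codimension two in $\cM$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1) we set $m=1$, $V=V_L$ and $Z=Z_L$. In case (2) we set
$m=2$, $V=V_L\oplus V_{L'}$ and $Z=Z_L\cap Z_{L'}$. Since
$\Theta(\cO_X)$ is not empty, $Z$ contains a direct sum of line bundles
if $N\geq2$. It is locally defined by $m$ equations, so each of its
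components has dimension at least $d-m$.

Let $\cH$ be the stack of pairs $(E,s)$, where $E\in\cM$ and $s:V\to E$
is non-zero on each of the $m$ summands of $V$. Its image in $\cM$ is
$Z$. Let $\cH'$ be the open part where $s$ is injective, and let $\cH''$
be its complement. The torus $\mathbf G_m^m$ acts freely on the fibers
of $\cH'\to\cM$ and of $\cH''\to\cM$ by scaling the summands. So the
non-empty fibers of these two maps have dimension at least $m$.

Assume $N>2(p-1)$. Since $e(V)=0$, Lemma \ref{extension count} shows
that $\cH'$ is empty or irreducible of dimension $d$.

Let $(E,s)\in\cH''$ and $S=s(V)$. The only non-zero subsheaves of $V$
of slope $1-g$ are the sums of some of its summands, because these
summands are stable and not isomorphic. The kernel of $s$ is non-zero
and contains no summand, so its slope is less than $1-g$. This means
that $e(S)\geq1$. On the other hand $\deg S\leq0$, since $E$ is
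semistable. Therefore the rank and the degree of $S$ lie in a finite
set which does not depend on $N$.

The corresponding Quot schemes of $V$ form families of finite type as
$L$ and $L'$ vary. So their dimensions are bounded by a constant $c$
independent of $N,L,L'$. We stratify $\cH''$ by the rank and the degree
of $S$, and apply Lemma \ref{extension count} to the fibers of the maps
to these Quot schemes. This gives
$$
\dim\cH''\leq c+d-N.
$$

Now let $N>c$. The image of $\cH''$ has dimension less than $d-m$, so
it is dense in no component of $Z$. Hence $Z$ is the closure of the
image of $\cH'$, which is irreducible of dimension at most $d-m$.
\end{proof}

\subsection{Good divisors}

\begin{definition}
Let $A$ be an abelian variety over an algebraically closed field $K$.
An ample prime divisor $D\subset A$ is called good if
\begin{enumerate}
\item $[n]^{-1}(D)$ is irreducible for every $n\geq1$, and
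\item $D+\eta\neq D$ for every non-zero $\eta\in A(K)$.
\end{enumerate}
\end{definition}

The translations preserving an ample divisor form a finite group. So
goodness is unchanged by an extension of algebraically closed fields.
It is also unchanged by translation.

\begin{proposition}\label{good}
Let $N\geq N_0$, and let $K$ be an algebraically closed extension of
$\kk$. Let $P\in\cM(K)$ be a bundle lying over the generic point of
$Z_{\cO}$. Then $\Theta(P)\subset J_K$, with its reduced structure, is a
good divisor through the origin. Its class is a positive rational
multiple of $\theta$.
\end{proposition}

\begin{proof}
We first prove that $\Theta(E)$ is good for a geometric generic point
$E$ of $\cM$. It is not the whole Jacobian, because $Z_{\cO}\neq\cM$.
By Theorem \ref{known} (3), it is the support of an ample divisor.

We write $u=\dim U$, regard the $Z_L$ as subsets of $U$, and set
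$$
Y_n=\{(E',L)\in U\times J\mid nL\in\Theta(E')\}.
$$
The set $Y_n\times_UY_n\subset U\times J\times J$ is locally defined by
two equations, so its components have dimension at least $u+2g-2$. Its
fiber over $(L,L')$ is $Z_{nL}\cap Z_{nL'}$. We apply Proposition
\ref{irreducible}. The part over the locus $nL=nL'$ has dimension
$u-1+g$, which is less than $u+2g-2$ because $g\geq2$. All other closed
fibers are irreducible of dimension $u-2$. Hence every component
dominates $J\times J$ and contains the general fiber. Therefore
$Y_n\times_UY_n$ is irreducible.

Let $\kappa$ be the function field of $U$, and let $Y$ be the generic
fiber of the surjection $Y_n\to U$. Then $Y\times_\kappa Y$ is
irreducible. So $Y$ is irreducible, and $\kappa$ is separably closed in
the function field of $Y_{red}$. This says that $Y$ is geometrically
irreducible, that is, $[n]^{-1}\Theta(E)$ is irreducible.

Suppose that $\Theta(E)+\eta=\Theta(E)$. By ampleness $\eta$ is a
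torsion point, so $\eta\in J(\kk)$. The set $Y_1$ is irreducible and
dominates $U$, so it is stable under translation by $\eta$. Its fibers
over $0$ and $\eta$ give $Z_{\cO}=Z_\eta$. By Proposition
\ref{irreducible}, $\eta=0$. Thus $\Theta(E)$ is good.

Now consider $P$. The map $(E',L)\mapsto(E'\otimes L,L)$ identifies the
image of $Y_1$ in $\cM\times J$ with $Z_{\cO}\times J$. Hence, if $L$ is
a geometric generic point of $J_K$, the bundle $P\otimes L^{-1}$ lies
over the generic point of $\cM$. Since
$\Theta(P\otimes L^{-1})=\Theta(P)+L$, the divisor $\Theta(P)$ is good.
It contains the origin because $P\in Z_{\cO}$. The assertion on its
class follows from its irreducibility and Theorem \ref{known} (3).
\end{proof}

\section{Algebraization of an isomorphism of formal groups}
\label{algebraization}

Let $A_1,A_2$ be abelian varieties of dimension $g\geq2$ over an
algebraically closed field $K$. Let $a:\widehat A_1\to\widehat A_2$ be
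an isomorphism of formal groups. We use it to identify both formal
groups with $\Spf K[[z]]$, where $z=(z_1,\dots,z_g)$. This gives flat
morphisms $\iota_i:\Spec K[[z]]\to A_i$.

\begin{proposition}\label{algebraic}
Let $D_i\subset A_i$ be good divisors through the origin. Assume that
$\iota_1^{-1}(D_1)=\iota_2^{-1}(D_2)$ as sets. Then $a$ is the
completion of an isomorphism of abelian varieties $f:A_1\to A_2$, and
$f(D_1)=D_2$.
\end{proposition}

The first step of the proof uses the germ of a translate as a Gauss map
of infinite order, in the spirit of the jet method of \cite{PZ}. The
second and third steps prove a special case of the analogue of Ax's
theorem on formal subgroups \cite{Ax}. For that problem in positive
characteristic see \cite{Ko} and the announcement in \cite[\S6]{G}. We
do not use these results.

\begin{proof}
Set $A=A_1\times A_2$ and $\iota=(\iota_1,\iota_2)$. Let
$\Gamma\subset\widehat A$ be the graph of $a$. For an extension field
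$\Omega$ of $K$, we write $\iota_{i,\Omega}$ and $\iota_\Omega$ for the
induced maps from $\Spec\Omega[[z]]$ to $A_{i,\Omega}$ and $A_\Omega$.

Choose an irreducible element $q\in K[[z]]$ defining a component of the
set $\iota_i^{-1}(D_i)$. Let $\Omega$ be an algebraic closure of the
fraction field of $K[[z]]/(q)$, and let $y:K[[z]]\to\Omega$ be the
natural map. It defines a point $x=(x_1,x_2)\in A(\Omega)$. By flatness,
$x_i$ lies over the generic point of $D_i$. Let $W\subset A$ be the
reduced closure of the image of $x$. It is an irreducible variety over
$K$, it contains the origin, and it maps onto $D_1$ and onto $D_2$.

\medskip
{\bf Step 1. The dimension of $W$ is $g-1$.}
The common formal group law is a homomorphism $K[[z]]\to K[[z]][[z']]$.
We apply $y$ to the coefficients of the powers of $z'$, and then rename
$z'$ as $z$. This gives a ring homomorphism
$\tau:K[[z]]\to\Omega[[z]]$. Since $\iota_i$ respects the group laws,
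\begin{equation}\label{translation}
\iota_i\circ\Spec(\tau)=x_i+\iota_{i,\Omega}
\quad\text{in }A_i(\Omega[[z]]).
\end{equation}
Pulling back the hypothesis by $\tau$, we obtain
\begin{equation}\label{germs}
\iota_{1,\Omega}^{-1}(D_{1,\Omega}-x_1)=
\iota_{2,\Omega}^{-1}(D_{2,\Omega}-x_2).
\end{equation}

Let $\sigma$ be an automorphism of $\Omega$ over the field $K(x_1)$. It
acts on $\Omega[[z]]$ through the coefficients and preserves the left
side of (\ref{germs}). So the prime divisors $D_{2,\Omega}-x_2$ and
$D_{2,\Omega}-\sigma x_2$ have the same non-empty inverse image under
the flat map $\iota_{2,\Omega}$. Therefore they have the same generic
point, and they are equal. Since $D_2$ is good, $\sigma x_2=x_2$. This
holds for all $\sigma$, so $K(x_1,x_2)$ is algebraic over $K(x_1)$.
Hence $\dim W=\dim D_1=g-1$.

\medskip
{\bf Step 2. The formal germ of $W_\Omega-x$ at the origin lies in
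$\Gamma_\Omega$.}
The constant term of $\tau(q)$ is $y(q)=0$. So the ring
$\Omega[[z]]/(\tau(q))$ has dimension at least $g-1$. The morphism
$\iota$ maps the integral scheme $\Spec K[[z]]/(q)$ into $W$. By
(\ref{translation}), $\iota_\Omega$ maps $\Spec\Omega[[z]]/(\tau(q))$
into $W_\Omega-x$. We get a homomorphism
$$
\widehat{\cO}_{W_\Omega-x,\,0}\to\Omega[[z]]/(\tau(q)),
$$
which is surjective because $\Gamma$ is closed in $\widehat A$.

As $K$ is algebraically closed, $W$ is smooth at its generic point. So
the ring on the left is a domain of dimension $g-1$, and the surjection
is an isomorphism. This proves the assertion.

The assertion is an inclusion of ideals, which can be tested modulo
each power of the maximal ideal. It is therefore insensitive to field
extensions. So it holds for every field valued point of $W$ lying over
the generic point.

\medskip
{\bf Step 3. $\Gamma$ is the formal group of an abelian subvariety
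containing $W$.}
Since $0\in W$, the sum $C=W+\dots+W$ of $n$ copies of $W$ is an abelian
subvariety of $A$ for large $n$. Let $(w_1,\dots,w_n)$ be a geometric
generic point of $W^n$, with values in a field $\Omega'$. By generic
flatness, the addition map
$$
\prod_{j=1}^n(W_{\Omega'}-w_j)\to C_{\Omega'}
$$
is flat at the origin. So it induces an injection of the completed
local rings there.

By Step 2 the germ of each factor lies in the subgroup
$\Gamma_{\Omega'}$. Hence the equations of $\Gamma$ pull back to zero,
and by injectivity they vanish on $\widehat C$. Thus
$\widehat C\subset\Gamma$ and $\dim C\leq g$.

The image of $C$ in $A_1$ is an abelian subvariety containing $D_1$. An
ample divisor is not an abelian subvariety when $g\geq2$, so this image
is $A_1$. We conclude that $\dim C=g$ and $\widehat C=\Gamma$. In
particular, the projections $\pi_i:C\to A_i$ are etale isogenies.

\medskip
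{\bf Step 4. The $\pi_i$ are isomorphisms.}
Choose an isogeny $\rho:A_i\to C$ such that $\pi_i\rho=[m]$ for some
$m\geq1$. Then $\pi_i^{-1}(D_i)=\rho([m]^{-1}D_i)$ is irreducible of
dimension $g-1$. It contains $W$, so
$$
\pi_1^{-1}(D_1)=W=\pi_2^{-1}(D_2).
$$
Let $\eta\in C(K)$ satisfy $\pi_2(\eta)=0$. Then $W+\eta=W$, so
$D_1+\pi_1(\eta)=D_1$. Since $D_1$ is good, $\pi_1(\eta)=0$, and hence
$\eta=0$. So the etale isogeny $\pi_2$ is an isomorphism. By symmetry
so is $\pi_1$, and we take $f=\pi_2\pi_1^{-1}$.
\end{proof}

\section{Reconstruction of the curve}
\label{reconstruction}

\subsection{Torelli theorem for admissible categories}

\begin{theorem}\label{main}
Let $X_1,X_2$ be curves over a perfect field $\kk$, with admissible
categories $\cT_1,\cT_2$, and let $\alpha:\cT_1\to\cT_2$ be a tensor
equivalence. Assume that $H^1(X_1,B_1\otimes E)\neq0$ for some
$E\in\cT_1$. Then there is an isomorphism $v:X_2\to X_1$ over $\kk$ such
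that the isomorphism $a$ of (\ref{formal iso}) is the completion of
$\pm v^*:J_1\to J_2$.
\end{theorem}

\begin{proof}
Set $E_1=E$ and $E_2=\alpha E$. After adding a trivial bundle to $E$,
we may assume that the rank of $E_i$ is at least the integer $N_0$
attached to $X_{i,\overline{\kk}}$, for both $i$. Let $\cM_i$ be the
moduli stack over $\kk$ containing $E_i$. Let $Z_i\subset\cM_i$ be the
locus where $H^1(X_i,B_i\otimes-)$ does not vanish. It is geometrically
irreducible by Proposition \ref{irreducible}.

Let $\Lambda$ be a hull of $\Def_{E_1}\simeq\Def_{E_2}$. Let $\cP_1$ be
the miniversal formal deformation of $E_1$, and let $\cP_2$ be its image
under the functors $\alpha_A$. Then $\cP_2$ is a miniversal deformation
of $E_2$. By Grothendieck's existence theorem, we regard $\cP_i$ as a
bundle on $X_{i,\Lambda}$. It defines a morphism
$$
\varphi_i:\Spec\Lambda\to\cM_i.
$$
This morphism is flat. Indeed, the completed local ring of a smooth
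chart of $\cM_i$ at a $\kk$-point over $E_i$ is versal. So it is a power
series ring over $\Lambda$, compatibly with the maps to $\cM_i$.

In the same way, write $\widehat J_1=\Spf\kk[[z]]$, let $\cL_1$ be the
universal deformation of $\cO_{X_1}$ over $\kk[[z]]$, and let $\cL_2$ be
its image. Then $\cL_2$ is the universal deformation of $\cO_{X_2}$
under the identification $a$. Set $R=\Lambda[[z]]$ and
$$
Q_i=H^1(X_{i,R},B_i\otimes\cP_i\otimes\cL_i).
$$
These are finite $R$-modules. Since $H^1$ is the top cohomology, their
formation commutes with arbitrary base change. Proposition
\ref{families} gives compatible isomorphisms between their reductions
modulo the powers of the maximal ideal. As $R$ is complete,
\begin{equation}\label{modules}
Q_1\simeq Q_2.
\end{equation}

We first put $z=0$ in (\ref{modules}) and take supports. This gives
$\varphi_1^{-1}(Z_1)=\varphi_2^{-1}(Z_2)$. This set contains the closed
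point by the assumption on $E$. Choose one of its generic points, and
let $K$ be an algebraic closure of the residue field there. Let $P_i$ be
the fiber of $\cP_i$ over $K$. Since both maps $\varphi_i$ are flat,
$P_i$ lies over the generic point of $Z_i$, for $i=1$ and $i=2$ at the
same time. By Proposition \ref{good}, $D_i=\Theta(P_i)$ is a good
divisor in $J_{i,K}$ through the origin.

Next we extend scalars in (\ref{modules}) by the homomorphism
$\Lambda[[z]]\to K[[z]]$. The bundle $\cP_i\otimes\cL_i$ becomes the
product of the constant family $P_i$ and the pull-back of the Poincar\'e
bundle by $\iota_i:\Spec K[[z]]\to J_{i,K}$. Taking supports, we obtain
$$
\iota_1^{-1}(D_1)=\iota_2^{-1}(D_2).
$$
By Proposition \ref{algebraic}, $a_K$ is the completion of an
isomorphism $f:J_{1,K}\to J_{2,K}$ with $f(D_1)=D_2$.

The class of $D_i$ is a positive rational multiple of $\theta_i$. So
$f^*\theta_2=c\,\theta_1$ for a positive rational number $c$. Both
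$f^*\theta_2$ and $\theta_1$ have top self-intersection $g!$, so $c=1$.

The graph of $f$ is the smallest closed subscheme of $(J_1\times J_2)_K$
containing all infinitesimal neighborhoods of the origin in the graph of
$a_K$. Intersections of ideals commute with extension of the base field,
and $a$ is defined over $\kk$. Hence $f$ is defined over $\kk$.

Finally we use the Torelli theorem in the form given in \cite{Se}. For
curves of genus at least two over a field, every isomorphism of their
polarized Jacobians is, up to sign, induced by an isomorphism of the
curves over that field. This gives $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro main}]
Apply Theorem \ref{main} to the categories $\Un(X_i)$ in case (1), and
to $\Un_p(X_i)$ in case (2). The bundle $E$ exists by Lemma \ref{basic}
(2) and (3).
\end{proof}

\subsection{The Cech DGA with its homotopy commutative structure}

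\begin{proof}[Proof of Theorem \ref{intro dga}]
Let $X$ be a curve and $C=R\Gamma(X,\cO_X)$. The functor
$V\mapsto V\otimes_C\cO_X$, from perfect $C$-modules to the derived
category of $X$, is $\kk$-linear, exact and symmetric monoidal. It is
fully faithful, because it is so on the shifts of the generator $C$. So
it identifies the closure of $C$ under extensions with $\Un(X)$.

Therefore an equivalence of the two $E_\infty$-algebras gives a tensor
equivalence $\Un(X_1)\simeq\Un(X_2)$, and the genera are equal. If one
of the curves is not ordinary, then $X_1\simeq X_2$ by Theorem
\ref{intro main} (1).

Conversely, let $X$ be ordinary, and let $\Delta$ be the pro-$p$
completion of $\pi_1(X,x)$. There are maps of $E_\infty$-algebras
$$
R\Gamma(\Delta,\Fp)\otimes\kk\to R\Gamma(X_{et},\Fp)\otimes\kk\to
R\Gamma(X,\cO_X).
$$
The Frobenius map on $H^*(X,\cO_X)$ is bijective. So the second map is a
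quasi-isomorphism, by the Artin-Schreier sequence. The first map is an
isomorphism on $H^0$ and $H^1$. Its source has no higher cohomology,
because $\Delta$ is free by Theorem \ref{shafarevich}. So both maps are
equivalences. Since $\Delta$ is free of rank $g$, the algebra
$R\Gamma(X,\cO_X)$ depends only on $g$.
\end{proof}

The assumptions on the genus and on the characteristic are needed. For
an elliptic curve, the Fourier-Mukai transform describes $\Un(X)$ in
terms of $\widehat J$ alone, and over an algebraically closed field all
supersingular elliptic curves have the same formal group. In
characteristic zero, $\pi^{uni}$ is the free pro-unipotent group on $g$
generators.

Theorem \ref{main} identifies the action of $\alpha$ on the formal
Picard group, up to sign. We have not proved the following more precise
statement.

\begin{conjecture}
Let $X_1$ and $X_2$ be non-ordinary curves over an algebraically closed
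field. Every tensor equivalence $\Un(X_1)\to\Un(X_2)$ is isomorphic to
$v^*$ for a unique isomorphism $v:X_2\to X_1$.
\end{conjecture}

\begin{thebibliography}{HKV}

\bibitem[Ax]{Ax}
J.~Ax, Some topics in differential algebraic geometry I: Analytic
subgroups of algebraic groups, Amer. J. Math. 94 (1972).

\bibitem[FG]{FG}
C.~Faber and G.~van der Geer, Complete subvarieties of moduli spaces and
the Prym map, J. Reine Angew. Math. 573 (2004).

\bibitem[G]{G}
From Ax-Schanuel to green fields in positive characteristic, preprint,
arXiv:2612.38613.

\bibitem[HKV]{HKV}
J.~W.~Helton, I.~Klep and J.~Vol\v ci\v c, Geometry of free loci and
factorization of noncommutative polynomials, Adv. Math. 331 (2018).

\bibitem[Ho]{Ho}
N.~Hoffmann, Moduli stacks of vector bundles on curves and the
King-Schofield rationality proof, in: Cohomological and geometric
approaches to rationality problems, Progr. Math. 282 (2010).

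\bibitem[J]{J}
K.~Joshi, Stability and locally exact differentials on a curve,
C. R. Math. Acad. Sci. Paris 338 (2004), arXiv:math/0402380.

\bibitem[Ko]{Ko}
P.~Kowalski, Ax-Schanuel condition in arbitrary characteristic,
arXiv:1402.1951.

\bibitem[Mo]{Mo}
S.~Mochizuki, The local pro-$p$ anabelian geometry of curves,
Invent. Math. 138 (1999).

\bibitem[MR]{MR}
S.~Mondal and E.~Reinecke, Unipotent homotopy theory of schemes,
arXiv:2302.10703.

\bibitem[N]{N}
M.~V.~Nori, The fundamental group-scheme, Proc. Indian Acad. Sci. Math.
Sci. 91 (1982), 73--122.

\bibitem[PZ]{PZ}
A.~Pillay and M.~Ziegler, Jet spaces of varieties over differential and
difference fields, Selecta Math. 9 (2003).

\bibitem[Pu]{Pu}
M.~Pulte, The fundamental group of a Riemann surface: mixed Hodge
structures and algebraic cycles, Duke Math. J. 57 (1988).

\bibitem[R]{R}
M.~Raynaud, Sections des fibr\'es vectoriels sur une courbe,
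Bull. Soc. Math. France 110 (1982), 103--125.

\bibitem[Se]{Se}
J.-P.~Serre, Appendix to: K.~Lauter, Geometric methods for improving the
upper bounds on the number of rational points on algebraic curves over
finite fields, J. Algebraic Geom. 10 (2001).

\bibitem[Sh]{Sh}
I.~R.~Shafarevich, On $p$-extensions, Mat. Sbornik 20 (1947).

\bibitem[Ta]{Ta}
A.~Tamagawa, Finiteness of isomorphism classes of curves in positive
characteristic with prescribed fundamental groups,
J. Algebraic Geom. 13 (2004).

\bibitem[T]{T}
T.~Terasoma, The Artin-Schreier DGA and the $\mathbf F_p$-fundamental
group of an $\mathbf F_p$ scheme, arXiv preprint (2009).

\bibitem[To]{To}
J.~Tong, Diviseur th\^eta et formes diff\'erentielles, arXiv:0712.2046.

\end{thebibliography}

\end{document}
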